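\documentclass{amsart}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\rate}{\mathbb I}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dint}{\mathrm d}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Limit theorems in $1$-symmetric convex bodies]{Independence and limit theorems for random vectors\\ in arbitrary $1$-symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

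\begin{abstract}
We extend the probabilistic approach to $\ell_p^n$-balls to the unit ball $K$ of an arbitrary $1$-symmetric norm on $\R^n$. First, $K$ lies in a Lorentz ball whose volume is at most $e^{Cn^{1/5}}\vol_n(K)$. This represents a uniform point of $K$ through independent exponential variables and gives a variational formula for the volume. The exponent $1/5$ is optimal. Second, any $k$ coordinates of a $1$-symmetric log-concave vector are within relative entropy $Ck/\sqrt n$ of being independent. Hence a Poincar\'e--Maxwell--Borel lemma holds in total variation for all such vectors when $k=o(\sqrt n)$, and this range is optimal too. Third, we prove a large deviations principle for the empirical measure for every rearrangement-invariant norm. Applications concern intersections of unit balls, deviations of $q$-norms, and isotropic constants.
\end{abstract}

\maketitle

\section{Introduction and main results}

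Much of what is known about random points in the unit ball $\B_p^n$ of $\ell_p^n$ goes back to one fact: such a point is a vector of independent random variables, divided by a common normalizing factor. This representation is due to Schechtman and Zinn \cite{SZ} and to Rachev and R\"uschendorf \cite{RR}, and was generalized by Barthe, Gu\'edon, Mendelson, and Naor \cite{BGMN}. It underlies the threshold for intersections of $\ell_p^n$-balls found by Schechtman and Schmuckenschl\"ager \cite{SS}, the Sanov-type theorem of Kim and Ramanan \cite{KR}, and the central limit theorems and deviation principles of Kabluchko, Prochno, and Th\"ale \cite{KPT1,KPT2}. It also explains why $o(n)$ coordinates of a random point in $\B_p^n$ are asymptotically independent. For $p=2$ this is the Poincar\'e--Maxwell--Borel lemma, see Diaconis and Freedman \cite{DF}.

Other symmetric sequence spaces have been treated one family at a time. For Orlicz balls, Gibbs measures replace the representation. They give volume asymptotics \cite{BW,KP}, a Maxwell principle \cite{JP}, and large deviations \cite{FP}. For the Lorentz spaces $\ell_{q,1}^n$, Kabluchko, Prochno, and Sonnleitner \cite{KPS} found a representation by exponential random variables, and Matzberger and Prochno \cite{MP} have recently studied Lorentz balls by large deviations methods. These works use the formula that defines the norm. For a general $1$-symmetric norm, a theorem of Sch\"utt \cite{Schuett} determines the volume of the unit ball up to a factor $C^n$. Variance bounds, such as the recently proved Kannan--Lov\'asz--Simonovits inequality \cite{BKL}, imply that a fixed number of coordinates are asymptotically independent in the weak sense. To our knowledge, no probabilistic representation, volume formula with subexponential error, or independence estimate in entropy has been available in this generality.

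The purpose of this paper is to show that the independence structure of $\ell_p^n$-balls is, up to errors whose order we determine, a consequence of symmetry and convexity alone.

We first fix the set-up. A convex body, a function, or a distribution on $\R^n$ is \emph{$1$-symmetric} if it is invariant under all permutations and sign changes of the coordinates. A random vector is \emph{log-concave} if it has a density $e^{-\psi}$ with $\psi:\R^n\to(-\infty,\infty]$ convex. For $x\in\R^n$ let $x_1^*\ge\dots\ge x_n^*$ be the numbers $|x_i|$ in decreasing order, put $x_{n+1}^*=0$, and define the \emph{spacings}
\[
d_j(x):=x_j^*-x_{j+1}^*,\qquad 1\le j\le n .
\]
A \emph{weight} is a vector $w$ with $w_1\ge\dots\ge w_n\ge0$ and $w_1>0$. With $W_j:=w_1+\dots+w_j$, the associated Lorentz norm and Lorentz ball are
\[
\|x\|_w:=\sum_{i=1}^nw_ix_i^*=\sum_{j=1}^nW_jd_j(x),\qquad \Lambda_w:=\{x\in\R^n:\|x\|_w\le n\}.
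\]
In terms of the spacings, $\Lambda_w$ is a simplex. Therefore, as in \cite{DV,KPS}, one has
\begin{equation}\label{eq:LorVol}
\vol_n(\Lambda_w)=\frac{(2n)^n}{W_1\cdots W_n},
\end{equation}
and a uniform point of $\Lambda_w$ is an independent, uniformly random signed permutation of the vector
\begin{equation}\label{eq:LorRep}
\bigg(\frac{n}{E_1+\dots+E_{n+1}}\sum_{j=i}^n\frac{E_j}{W_j}\bigg)_{i=1}^n .
\end{equation}
Here and below, $E_1,E_2,\dots$ are independent standard exponential random variables. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\subsection{Probabilistic representation and volume}

For $x\in\R^n$ and a $1$-symmetric convex body $K$, put
\[
\Phi(x):=\log(2^nn!)+\sum_{j=1}^n\big(1+\log d_j(x)\big),\qquad \Phi(K):=\max_{x\in K}\Phi(x).
\]
The function $\Phi$ is strictly concave on the cone $\cW:=\{x_1>\dots>x_n>0\}$. Thus $\Phi(K)$ is the value of a convex optimization problem, which has a unique solution in $K\cap\cW$.

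\begin{thmalpha}[Representation theorem]\label{thm:A}
Let $K\subset\R^n$ be a $1$-symmetric convex body and let $x$ maximize $\Phi$ on $K\cap\cW$. Then the numbers $W_j=1/d_j(x)$ are the partial sums of a weight $w$, we have $K\subseteq\Lambda_w$, and
\begin{equation}\label{eq:A}
\Phi(K)-Cn^{1/5}\le\log\vol_n(K)\le\log\vol_n(\Lambda_w)\le\Phi(K).
\end{equation}
The exponent is optimal: for every large $n$ there is a $1$-symmetric convex body $K\subset\R^n$ such that every Lorentz ball containing $K$ has volume at least $e^{cn^{1/5}}\vol_n(K)$.
\end{thmalpha}

In probabilistic terms, a uniform point of $K$ is the explicit random vector described by \eqref{eq:LorRep}, conditioned on an event of probability at least $e^{-Cn^{1/5}}$. In geometric terms, \eqref{eq:A} determines $\vol_n(K)^{1/n}$ up to a factor $1+O(n^{-4/5})$, uniformly over all $1$-symmetric bodies.

\begin{rmk}
The upper bound in \eqref{eq:A} is an instance of the maximum entropy method for volumes, see Barvinok and Hartigan \cite{BH} and Barvinok and Rudelson \cite{BR}. The substance of the theorem is the lower bound, where the exponent $1/5$ comes from a small ball estimate for an integrated random walk. It matches the rate $n^{-4/5}$ of log-concave density estimation on the line \cite{KS}.
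\end{rmk}

\subsection{The Poincar\'e--Maxwell--Borel lemma}

We write $\KL(\cdot\,\|\,\cdot)$ for relative entropy and $d_{\rm TV}$ for the total variation distance. The next theorem applies to the uniform distribution on any $1$-symmetric convex body. It also covers the log-concave members of the family of distributions on $\B_p^n$ considered in \cite{BGMN,KPT2}.

\begin{thmalpha}[Poincar\'e--Maxwell--Borel lemma]\label{thm:B}
Let $X$ be a $1$-symmetric log-concave random vector in $\R^n$ and let $\mu_k$ be the distribution of $(X_1,\dots,X_k)$. Then
\begin{equation}\label{eq:B}
\KL(\mu_k\,\|\,\mu_1^{\otimes k})\le \frac{Ck}{\sqrt n},\qquad 1\le k\le n.
\end{equation}
In particular, $d_{\rm TV}(\mu_{k_n},\mu_1^{\otimes k_n})\to0$ whenever $k_n=o(\sqrt n)$. If $X$ is uniformly distributed on
\[
\{x\in\R^n: n\|x\|_\infty+\|x\|_1\le n\},
\]
then this convergence holds only if $k_n=o(\sqrt n)$.
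\end{thmalpha}

So the range $k=o(n)$ known for $\ell_p^n$-balls does not extend to all symmetric norms, and the universal threshold is exactly $\sqrt n$. For $k=n$, and with $h$ denoting differential entropy, \eqref{eq:B} reads
\begin{equation}\label{eq:total}
0\le n\,h(X_1)-h(X)\le C\sqrt n .
\end{equation}
The order $\sqrt n$ is attained in the example, as the proof will show. For general isotropic log-concave vectors, the distance to independence is tied to the slicing problem and is measured on the scale $n$, see Bobkov and Madiman \cite{BM}.

\subsection{Large deviations principle}

To pass to a limit, the norms in different dimensions have to be related. Let $N$ be a rearrangement-invariant Banach function norm on $(0,1)$ in the sense of \cite{BS}, which includes the Fatou property. For a probability measure $\rho$ on $\R$, let $N(\rho)$ be the norm of its quantile function. Put
\[
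L_x:=\frac1n\sum_{i=1}^n\delta_{x_i},\qquad K_n:=\{x\in\R^n:N(L_x)\le1\},\qquad h_N:=\sup\{h(\rho):N(\rho)\le1\},
\]
where $h(\rho)=-\infty$ if $\rho$ has no density. The sets $K_n$ are $1$-symmetric convex bodies. For instance, the $L_p$-norm gives $K_n=n^{1/p}\B_p^n$.

\begin{thmalpha}[Large deviations principle]\label{thm:C}
Let $X^{(n)}$ be uniformly distributed on $K_n$. Then $\frac1n\log\vol_n(K_n)\to h_N$, and the empirical measures $L_{X^{(n)}}$ satisfy a large deviations principle (LDP) in the weak topology with speed $n$ and good rate function
\[
\rate(\rho)=\begin{cases}h_N-h(\rho)&:N(\rho)\le1\\ +\infty&:\text{otherwise}.\end{cases}
\]
The function $\rate$ has a unique zero $\rho_N$, which is even and log-concave.
\end{thmalpha}

This puts large deviations results of the kind obtained in \cite{FP,KR,MP} for particular families into one statement. It also identifies the limit of the marginal $\mu_1=\E L_{X^{(n)}}$ in Theorem \ref{thm:B} as the maximum entropy distribution $\rho_N$. Its proof is softer than those of Theorems \ref{thm:A} and \ref{thm:B} and does not depend on them.

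\begin{rmk}
The Gaussian fluctuations of the $q$-norm in \cite{KPT2} cannot be extended to all $1$-symmetric bodies. If $X$ is uniform on $[-1,1]^n\cap\sqrt{n/3}\,\B_2^n$, then $(\|X\|_2^2-n/3)/\sqrt n$ converges to a Gaussian variable conditioned to be negative.
\end{rmk}

\subsection{Structure}

Section \ref{sec:appl} contains applications, and Section \ref{sec:prelim} collects the known results we use. In Section \ref{sec:perm} we estimate the volume of a permutohedron, which is the central step. Theorems \ref{thm:A}, \ref{thm:B}, and \ref{thm:C} are then proved in Sections \ref{sec:A}, \ref{sec:B}, and \ref{sec:C}.

\section{Application to intersections and isotropic constants}\label{sec:appl}

\subsection{Intersections of unit balls and deviations of norms}

The intersection of two $1$-symmetric convex bodies is again such a body. Applying \eqref{eq:A} twice gives the following.

\begin{cor}\label{cor:inter}
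If $K,K'\subset\R^n$ are $1$-symmetric convex bodies and $X$ is uniform on $K$, then
\[
\big|\log\Pro[X\in K']+\Phi(K)-\Phi(K\cap K')\big|\le Cn^{1/5}.
\]
\end{cor}

For $K'=r\B_q^n$ with $q\ge1$, this gives the logarithmic asymptotics of the lower tail of $\|X\|_q$ in an arbitrary $1$-symmetric body, at every speed of larger order than $n^{1/5}$. It therefore covers large deviations as well as moderate deviations of speed $b_n^2$ with $b_n/n^{1/10}\to\infty$. At speed $n$, Theorem \ref{thm:C} describes both tails.

\begin{cor}
In the setting of Theorem \ref{thm:C}, let $0<q<p$ and suppose that $N$ dominates a positive multiple of the $L_p$-norm. Put $m_q(\rho)=(\int|t|^q\,\rho(\dint t))^{1/q}$. Then $n^{-1/q}\|X^{(n)}\|_q$ satisfies an LDP with speed $n$ and good rate function $r\mapsto\inf\{\rate(\rho):m_q(\rho)=r\}$. In particular,
\[
\frac{\vol_n(K_n\cap rn^{1/q}\B_q^n)}{\vol_n(K_n)}\longrightarrow\begin{cases}0&:r<m_q(\rho_N)\\1&:r>m_q(\rho_N),\end{cases}
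\]
exponentially fast in both cases.
\end{cor}

\begin{proof}
The $p$-th moments are bounded on $\{\rho:N(\rho)\le1\}$, so $m_q$ is weakly continuous on this set. The contraction principle \cite[Theorem 4.2.1]{DZ} gives the LDP. Its rate function vanishes only at $m_q(\rho_N)$.
\end{proof}

For the $L_p$-norm, this recovers the uniform case of \cite[Theorem D(1)]{KPT2} and the case $q<p$ of the threshold in \cite{SS}.

\subsection{The isotropic constant}

If $X$ is uniform on a $1$-symmetric convex body $K$, the isotropic constant of $K$ is $L_K=(\Var X_1)^{1/2}\vol_n(K)^{-1/n}$. The cube has $L_K=1/\sqrt{12}$ and is conjectured to be the maximizer among centrally symmetric bodies. For $1$-symmetric bodies this is asymptotically true.

\begin{cor}
Every $1$-symmetric convex body $K\subset\R^n$ satisfies
\[
L_K=\big(1+O(n^{-1/2})\big)\,(\Var X_1)^{1/2}e^{-h(X_1)}\le\frac{1+Cn^{-1/2}}{\sqrt{12}} .
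\]
\end{cor}

\begin{proof}
The identity is \eqref{eq:total}, because $h(X)=\log\vol_n(K)$. By Madiman, Nayar, and Tkocz \cite{MNT}, every even log-concave random variable $V$ satisfies $e^{2h(V)}\ge12\Var V$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Rearrangements}

For $x\in\R^n$ and $1\le k\le n$ put
\begin{equation}\label{eq:Sk}
S_k(x):=\sum_{i=1}^kx_i^*=\sum_{j=1}^n\min(j,k)\,d_j(x).
\end{equation}
For all $t\ge0$ we have $S_k(x)\le kt+\sum_i(|x_i|-t)_+$, with equality at $t=x_k^*$. The \emph{permutohedron} $P(x)$ is the convex hull of the signed permutations of $x$. By a classical theorem on majorization \cite[Section 4.C]{MOA},
\begin{equation}\label{eq:major}
P(x)=\{y\in\R^n:S_k(y)\le S_k(x)\text{ for }1\le k\le n\}.
\end{equation}
The spacings map $\cW$ linearly onto $(0,\infty)^n$ with determinant $1$. Up to a null set, $\R^n$ is the disjoint union of the $2^nn!$ images of $\cW$ under signed permutations.

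A norm $N$ as in Theorem \ref{thm:C} has the following properties \cite[Chapters 1 and 2]{BS}. It is finite on bounded functions, dominates a positive multiple of the $L_1$-norm, and is lower semi-continuous under almost everywhere convergence. Moreover, if $f^*$ denotes the decreasing rearrangement of $|f|$, then
\begin{equation}\label{eq:HLP}
\int_0^uf^*\le\int_0^ug^*\ \text{ for all }u\in(0,1)\quad\Longrightarrow\quad N(f)\le N(g).
\end{equation}

\subsection{Log-concavity and entropy}

By Pr\'ekopa's theorem, marginals of log-concave functions are log-concave. If $V$ is a real log-concave random variable with variance $s^2$, then $\E(V-\E V)^4\le Cs^4$ and the density of $V$ is at most $C/s$. If $V\ge0$, then also $\E V^2\le C(\E V)^2$. See \cite[Chapter 2]{BGVV} for these facts.

We use the Brascamp--Lieb inequality \cite{BL} in the following form. Let $U$ have density $e^{-\psi_0-\psi_1}$ on an open convex set, where $\psi_0$ is smooth with positive definite Hessian and $\psi_1$ is convex with values in $(-\infty,\infty]$. Then, for smooth square-integrable $F$,
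\begin{equation}\label{eq:BL}
\Var F(U)\le\E\big\langle(\nabla^2\psi_0(U))^{-1}\nabla F(U),\nabla F(U)\big\rangle .
\end{equation}

Entropy is subadditive, and a non-negative random variable with mean $m$ has entropy at most $1+\log m$. Applied to the spacings of a $1$-symmetric random vector $X$ with a density and finite mean, this gives
\begin{equation}\label{eq:maxent}
h(X)=\log(2^nn!)+h\big(d_1(X),\dots,d_n(X)\big)\le\Phi(\E X^*).
\end{equation}
For exchangeable $X$, Han's inequality states that $h(X_1,\dots,X_k)\ge\frac kn\,h(X)$. We also use Pinsker's inequality $2d_{\rm TV}^2\le\KL$. Both can be found in \cite{CT}.

Finally, let $\rho$ be a probability measure on $\R$ with finite mean and finite entropy. D\"umbgen, Samworth, and Schuhmacher \cite[Theorem 2.2 and Remark 2.3]{DSS} show that there is a log-concave probability measure $\hat\rho$, the \emph{log-concave projection} of $\rho$, such that $\int g\,\dint\hat\rho\le\int g\,\dint\rho$ for all convex $g$, with equality when $e^{-g}$ is the density of $\hat\rho$. In particular,
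\begin{equation}\label{eq:proj}
h(\hat\rho)=h(\rho)+\KL(\rho\,\|\,\hat\rho).
\end{equation}

\section{Proof of the main results}

\subsection{The volume of a permutohedron}\label{sec:perm}

We begin with a lower bound for the probability of an intersection of slabs. The use of entropy to bound small ball probabilities is familiar from the Gaussian theory, see Kuelbs and Li \cite{KL}. Here Jensen's inequality takes the place of symmetry.

\begin{lemma}[Intersections of slabs]\label{lem:slabs}
Let $\xi$ be a centered log-concave random vector in $\R^n$, let $u_1,\dots,u_M\in\R^n$, and let $r_1,\dots,r_M>0$. Put $\sigma_i^2=\E\langle u_i,\xi\rangle^2$. Then
\[
\log\Pro\big[|\langle u_i,\xi\rangle|\le r_i\text{ for all }i\big]\ge-C\sum_{i=1}^M\log\Big(1+\frac{\sigma_i}{r_i}\Big).
\]
\end{lemma}

\begin{proof}
The function $G(y)=\Pro[|\langle u_i,\xi-y\rangle|\le r_i\text{ for all }i]$ is log-concave by Pr\'ekopa's theorem. Let $n_i(y)=\lfloor\langle u_i,y\rangle/r_i+1/2\rfloor$. Then $G(y)\ge\Pro[n_i(\xi)=n_i(y)\text{ for all }i]$. Writing $H$ for the Shannon entropy, Jensen's inequality gives
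\[
\log G(0)\ge\E\log G(\xi)\ge-H\big(n_1(\xi),\dots,n_M(\xi)\big)\ge-\sum_{i=1}^MH\big(n_i(\xi)\big).
\]
Let $V$ be an integer-valued random variable with $\E|V|\le a$. Comparing its law with the probability weights proportional to $(a/(1+a))^{|k|}$, $k\in\mathbb Z$, we get
\[
H(V)\le\log(1+2a)+a\log(1+1/a)\le C\log(1+\sqrt a).
\]
Since $|\lfloor v+1/2\rfloor|\le4v^2$ for all real $v$, this applies to $V=n_i(\xi)$ with $a=4\sigma_i^2/r_i^2$.
\end{proof}

\begin{prop}[Volume of a permutohedron]\label{prop:perm}
Let $x\in\cW$ and suppose that its spacings $d_j=d_j(x)$ are non-increasing, while $jd_j$ is non-decreasing in $j$. Then
\[
\log\vol_n(P(x))\ge\Phi(x)-Cn^{1/5}.
\]
\end{prop}

\begin{proof}
We shrink the spacings slightly, randomize them, and show that the resulting point stays in $P(x)$ with probability at least $e^{-Cn^{1/5}}$.

\smallskip
\emph{Step 1: the random point.} Put $\delta_j=(1-\frac12j^{-4/5})d_j$ and $\xi_j=E_j-1$. Let $Y\in\cW$ have spacings $\delta_jE_j$, and define
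\[
T(k):=\sum_{j=1}^n\min(j,k)\,\delta_j\xi_j,\qquad k=1,2,\dots
\]
By \eqref{eq:Sk} and the monotonicity of $(d_j)$, we have for $k\le n$
\[
S_k(Y)=S_k(x)+T(k)-\frac12\sum_{j=1}^n\min(j,k)j^{-4/5}d_j\le S_k(x)+T(k)-\frac13k^{6/5}d_k .
\]
Let $\kappa$ run through the powers of two with $1\le\kappa\le n$, and put $A_\kappa=\kappa^{6/5}d_\kappa$. The sequence $k^{6/5}d_k$ is non-decreasing. By \eqref{eq:major}, it follows that $Y\in P(x)$ as soon as
\begin{equation}\label{eq:goal}
|T(k)|\le A_\kappa/3\qquad\text{for all }\kappa\text{ and all integers }k\in[\kappa,2\kappa].
\end{equation}

\emph{Step 2: a dyadic decomposition.} For a dyadic subinterval $J=[a,b]$ of $[\kappa,2\kappa]$ of length $m\in\{2,4,\dots,\kappa\}$, put
\[
T_J:=T\Big(\frac{a+b}2\Big)-\frac{T(a)+T(b)}2,\qquad \lambda_m:=\frac{m}{\kappa^{4/5}} .
\]
Comparing the piecewise linear interpolants of $T$ on successive dyadic grids, we obtain for integers $k\in[\kappa,2\kappa]$
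\[
|T(k)|\le\max\{|T(\kappa)|,|T(2\kappa)|\}+\sum_m\max_{|J|=m}|T_J| .
\]
Let $\mathcal A$ be the event that $|\xi_1+\dots+\xi_n|\le1$ and that, for all $\kappa$ and $J$,
\[
|T(\kappa)|\le\frac{A_\kappa}6,\qquad|T(2\kappa)|\le\frac{A_\kappa}6,\qquad|T_J|\le\frac{A_\kappa}{80}\min(\lambda_m,\lambda_m^{-1})^{1/4}.
\]
Since $\sum_m\min(\lambda_m,\lambda_m^{-1})^{1/4}\le2/(1-2^{-1/4})<13$, the event $\mathcal A$ implies \eqref{eq:goal}.

\smallskip
\emph{Step 3: the probability of $\mathcal A$.} We apply Lemma \ref{lem:slabs} to $\xi=(\xi_1,\dots,\xi_n)$. The coefficient of $\xi_j$ in $T_J$ vanishes unless $a<j<b$, and then its absolute value is at most $md_\kappa$. Hence
\[
(\E T_J^2)^{1/2}\le m^{3/2}d_\kappa=A_\kappa\lambda_m^{3/2}.
\]
There are $\kappa/m=\kappa^{1/5}/\lambda_m$ intervals of length $m$. For a given $\kappa$, the conditions on the $T_J$ therefore contribute at most
\[
\kappa^{1/5}\bigg(\sum_{\lambda_m\ge1}\frac{\log(1+80\lambda_m^{7/4})}{\lambda_m}+\sum_{\lambda_m<1}80\lambda_m^{1/4}\bigg)\le C\kappa^{1/5}
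\]
to the sum in Lemma \ref{lem:slabs}. Summation over $\kappa$ gives $Cn^{1/5}$.

Both monotonicity assumptions together give $\min(j,\kappa)d_j\le\kappa d_\kappa$ for all $j$. So $T(\kappa)$ and $T(2\kappa)$ have standard deviation at most $2\sqrt nA_\kappa$. Each of the remaining $O(\log(2n))$ conditions thus contributes at most $C\log(2n)$. Altogether, $\Pro[\mathcal A]\ge e^{-Cn^{1/5}}$.

\smallskip
\emph{Step 4: conclusion.} On $\mathcal A$ we have $Y\in P(x)\cap\cW$, and the density of $Y$, evaluated at $Y$, is $e^{-\sum_jE_j}/\prod_j\delta_j\le e^{1-n}/\prod_j\delta_j$. Consequently,
\[
\vol_n(P(x))=2^nn!\,\vol_n(P(x)\cap\cW)\ge2^nn!\,e^{n-1}\,\Pro[\mathcal A]\prod_{j=1}^n\delta_j .
\]
It remains to note that $\prod_j(\delta_j/d_j)\ge\exp(-\sum_jj^{-4/5})\ge e^{-5n^{1/5}}$.
\end{proof}

\subsection{Proof of the representation theorem (Theorem \ref{thm:A})}\label{sec:A}

\subsubsection{The estimate}
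Let $x$ be the maximizer and put $W_j=1/d_j(x)$, $W_0=0$, and $w_j=W_j-W_{j-1}$. For $y\in K$ and small $s>0$, the point $x+s(y-x)$ lies in $K\cap\cW$. Differentiating $\Phi$ at $s=0$, and writing $y_{n+1}=0$, we find
\[
\langle w,y\rangle=\sum_{j=1}^nW_j(y_j-y_{j+1})\le n=\langle w,x\rangle .
\]
If $y$ arises from $x$ by exchanging the coordinates $i$ and $i+1$, this gives $w_i\ge w_{i+1}$. If $y$ arises by changing the sign of $x_n$, it gives $w_n\ge0$. Hence $w$ is a weight. Since $y^*\in K$ whenever $y\in K$, it also gives $K\subseteq\Lambda_w$. By \eqref{eq:LorVol} and $n^n\le e^nn!$,
\[
\vol_n(\Lambda_w)=(2n)^n\prod_{j=1}^nd_j(x)\le e^{\Phi(x)}.
\]
Because $w$ is a weight, $W_j$ is non-decreasing and $W_j/j$ is non-increasing. So Proposition \ref{prop:perm} applies to $x$, and $P(x)\subseteq K$ completes the proof of \eqref{eq:A}.

\subsubsection{Optimality}
Let $x\in\cW$ have spacings $d_j=1/W_j$, where now $W_j=\frac1n\sum_{k=1}^n\min(j,k)\le n$, and let $K=P(x)$. If a Lorentz ball $\Lambda_v$ contains $x$, then \eqref{eq:LorVol} and the inequality of arithmetic and geometric means give
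\[
\vol_n(\Lambda_v)\ge(2n)^n\prod_{j=1}^nd_j\ge\frac{e^{\Phi(x)}}{e\sqrt n}.
\]
It is therefore enough to prove that $\vol_n(K)\le e^{\Phi(x)-cn^{1/5}}$ for large $n$.

Put $\xi_j=E_j-1$ and $T(k)=\sum_j\min(j,k)d_j\xi_j$. The point with spacings $d_jE_j$ belongs to $K$ exactly when $T(k)\le0$ for all $k\le n$. By the choice of $W_j$ we have $\sum_j\xi_j=\frac1n\sum_kT(k)$. Thus
\begin{equation}\label{eq:area}
\vol_n(K)=e^{\Phi(x)}\,\E\Big[e^{\sum_j\xi_j}\mathbf 1_{\{T(k)\le0\text{ for all }k\le n\}}\Big]\le e^{\Phi(x)}\,\E\exp\Big(-\frac1n\sum_{k=1}^n|T(k)|\Big).
\end{equation}
Let $m=\lceil n^{4/5}\rceil$ and choose $\lfloor n/(3m)\rfloor$ disjoint blocks $B=\{b+1,\dots,b+3m\}$ in $\{1,\dots,n\}$. For each block put
\[
U_B:=\sum_{k=b+1}^{b+m}\big(2T(k+m)-T(k)-T(k+2m)\big)=\sum_{j\in B}\gamma_jd_j\xi_j,\qquad\gamma_j:=\sum_{k=b+1}^{b+m}\big(m-|j-k-m|\big)_+ .
\]
The variables $U_B$ are independent, and $|U_B|\le2\sum_{k\in B}|T(k)|$. Since $\sum_{j\in B}\gamma_j=m^3$ and $d_j\ge1/n$, the Cauchy--Schwarz inequality gives
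\[
\Var(U_B/n)\ge\frac{m^5}{3n^4}\ge\frac13 .
\]
Being log-concave, $U_B/n$ has a density bounded by an absolute constant. Hence $\E e^{-|U_B|/(2n)}\le e^{-c}$, and the last expectation in \eqref{eq:area} is at most $e^{-c\lfloor n/(3m)\rfloor}$. \hfill$\Box$

\subsection{Proof of the Poincar\'e--Maxwell--Borel lemma (Theorem \ref{thm:B})}\label{sec:B}

Let $X$ have density $e^{-\psi}$. We take $\psi$ lower semi-continuous, so that it is $1$-symmetric. Being convex as well, it is non-decreasing in each $|x_i|$. Put
\[
D_j:=d_j(X),\qquad\bar x:=\E X^*,\qquad\bar d_j:=\E D_j=d_j(\bar x)>0,\qquad s_i:=\Big(\sum_{j\ge i}\bar d_j^{\,2}\Big)^{1/2}.
\]
The proof has three steps.
\begin{enumerate}
\item We bound $h(X)$ from below by the volume of $P(\bar x)$, and control the fluctuations of $X^*$.
\item We compare $\bar x$ with the mean rearrangement of a vector with independent coordinates.
\item We apply Theorem \ref{thm:A} to $P(\bar x)$ and turn this comparison into an entropy estimate.
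\end{enumerate}

In the first lemma, part (b) is an analogue of classical monotonicity properties of spacings \cite{BP}, and part (c) rests on a weighted Poincar\'e inequality of Klartag \cite{Klartag}. We include the short arguments.

\begin{lemma}[The rearranged vector]\label{lem:spacings}
The following assertions hold.
\begin{enumerate}
\item[(a)] $\log\vol_n(P(\bar x))\le h(X)$.
\item[(b)] $\bar d_1\ge\dots\ge\bar d_n$.
\item[(c)] $\E(X_i^*-\bar x_i)^4\le Cs_i^4$ for $1\le i\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By convexity and symmetry, $\psi\le\psi(\bar x)$ on $P(\bar x)$. Hence $\vol_n(P(\bar x))\le e^{\psi(\bar x)}$. By Jensen's inequality, $\psi(\bar x)\le\E\psi(X^*)=\E\psi(X)=h(X)$.

(b) On $(0,\infty)^n$, the vector $D=(D_1,\dots,D_n)$ has the density
\[
g(d)=2^nn!\exp\big(-\psi(d_1+\dots+d_n,\ d_2+\dots+d_n,\ \dots,\ d_n)\big),
\]
which is log-concave and non-increasing in each variable. Let $e_1,\dots,e_n$ be the standard basis. Replacing $d$ by $d+te_j$ adds $t$ to the first $j$ arguments of $\psi$. Therefore $g(d+te_{j+1})\le g(d+te_j)$ for $t>0$. Integrating over $d\in(0,\infty)^n$ gives $\Pro[D_{j+1}>t]\le\Pro[D_j>t]$.

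(c) The vector $U=(\sqrt{D_j})_{j=1}^n$ has density proportional to $e^{-\psi_0-\psi_1}$, where $\psi_0(u)=-\sum_j\log u_j$ and $\psi_1(u)=-\log g(u_1^2,\dots,u_n^2)$. The function $\psi_1$ is convex because $-\log g$ is convex and non-decreasing in each variable. Applying \eqref{eq:BL} to $F(u)=\sum_{j\ge i}u_j^2$ yields
\[
\Var X_i^*\le4\sum_{j\ge i}\E D_j^2\le Cs_i^2 .
\]
Since $X_i^*=\sum_{j\ge i}D_j$ is log-concave, the bound on the fourth moment follows.
\end{proof}

Let $Z=(Z_1,\dots,Z_n)$ have independent coordinates, each distributed as $X_1$, and put $\bar z:=\E Z^*$.

\begin{lemma}[Comparison with independent coordinates]\label{lem:compare}
For $\sqrt n\le k\le n$,
\[
S_k(\bar z)\le\sum_{j=1}^n\min(j,k)\Big(1+\frac C{\sqrt j}\Big)\bar d_j .
\]
\end{lemma}

\begin{proof}
Take $t=\bar x_k$. The vectors $Z$ and $X$ have the same one-dimensional marginals, so
\begin{equation}\label{eq:stoploss}
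S_k(\bar z)=\E S_k(Z)\le kt+\sum_{i=1}^n\E(X_i^*-t)_+=S_k(\bar x)+\sum_{i=1}^n\varepsilon_i,
\end{equation}
where $\varepsilon_i:=\E(X_i^*-t)_+-(\bar x_i-t)_+$. Put $R_k=s_1+\dots+s_k$. By Lemma \ref{lem:spacings}(c), $\varepsilon_i\le\E|X_i^*-\bar x_i|\le Cs_i$. As $(s_i)$ is decreasing, the indices $i<2k$ contribute at most $CR_k$ to the sum of the $\varepsilon_i$.

For $i\ge2k$, Lemma \ref{lem:spacings}(b) gives $t-\bar x_i\ge(i-k)\bar d_i\ge i\bar d_i/2$ and $s_i\le\sqrt n\,\bar d_i$. Using $(v-a)_+\le v^4/a^3$ for $a>0$, we obtain
\[
\varepsilon_i\le\frac{Cs_i^4}{(t-\bar x_i)^3}\le Cs_k\frac{n^{3/2}}{i^3}.
\]
Since $k\ge\sqrt n$, these indices contribute at most $Cs_kn^{3/2}/k^2\le Cks_k\le CR_k$.

It remains to estimate $R_k$. A non-increasing, non-negative sequence $(b_l)$ is a non-negative combination of indicators of initial segments. The triangle inequality therefore gives $\|b\|_2\le\sum_lb_l(\sqrt l-\sqrt{l-1})\le\sum_lb_l/\sqrt l$. Applying this to $(\bar d_j)_{j\ge i}$, we get
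\[
R_k\le\sum_{j=1}^n\bar d_j\sum_{i=1}^{\min(j,k)}\frac1{\sqrt{j-i+1}}\le\sum_{j=1}^n2\bar d_j\Big(\sqrt j-\sqrt{j-\min(j,k)}\Big)\le\sum_{j=1}^n\frac{2\min(j,k)}{\sqrt j}\,\bar d_j .
\]
Together with \eqref{eq:stoploss} and \eqref{eq:Sk}, this proves the lemma.
\end{proof}

\subsubsection{The estimate}
Apply Theorem \ref{thm:A} to the body $P(\bar x)$. Let $w$ be the resulting weight, and put
\[
\Phi_0:=\Phi(P(\bar x))=\log(2^nn!)+n-\sum_{j=1}^n\log W_j,\qquad r_j:=W_j\bar d_j .
\]
By \eqref{eq:A}, Lemma \ref{lem:spacings}(a), and \eqref{eq:maxent},
\begin{equation}\label{eq:chain}
\Phi_0-Cn^{1/5}\le h(X)\le\Phi(\bar x)=\Phi_0+\sum_{j=1}^n\log r_j .
\end{equation}
Moreover, $\sum_jr_j=\|\bar x\|_w\le n$ because $\bar x\in\Lambda_w$. Hence the non-negative numbers $r_j-1-\log r_j$ have sum at most $Cn^{1/5}$. Since $r\le2+2(r-1-\log r)$ for all $r>0$, it follows that
\begin{equation}\label{eq:rj}
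\sum_{j=1}^n\frac{r_j}{\sqrt j}\le C\sqrt n .
\end{equation}

Lemma \ref{lem:compare} is only available for $k\ge m:=\lceil\sqrt n\rceil$, so we modify the weight. Put $W_j'=jW_m/m$ for $j\le m$ and $W_j'=W_j$ for $j\ge m$. The sequence $(W_j')_{j=0}^n$ is concave, non-decreasing, and linear on $\{0,\dots,m\}$. Thus there are $a_m,\dots,a_n\ge0$ with
\[
W_j'=\sum_{k=m}^na_k\min(j,k).
\]
Furthermore, $W_j'\le W_j$ for all $j$, and $\sum_j\log(W_j/W_j')\le\sum_{j\le m}\log(m/j)\le m$. By \eqref{eq:Sk}, Lemma \ref{lem:compare}, and \eqref{eq:rj},
\[
\sum_{j=1}^nW_j'd_j(\bar z)=\sum_{k=m}^na_kS_k(\bar z)\le\sum_{j=1}^nW_j'\Big(1+\frac C{\sqrt j}\Big)\bar d_j\le n+C\sqrt n .
\]
Now apply \eqref{eq:maxent} to $Z$, and use $1+\log d\le W'd-\log W'$ for $d,W'>0$. This gives
\[
n\,h(X_1)=h(Z)\le\Phi(\bar z)\le\log(2^nn!)+\sum_{j=1}^n\big(W_j'd_j(\bar z)-\log W_j'\big)\le\Phi_0+C\sqrt n .
\]
With the first inequality in \eqref{eq:chain}, this proves \eqref{eq:total}. Han's inequality then yields
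\begin{equation}\label{eq:Han}
\KL(\mu_k\,\|\,\mu_1^{\otimes k})=k\,h(X_1)-h(X_1,\dots,X_k)\le\frac kn\big(n\,h(X_1)-h(X)\big)\le\frac{Ck}{\sqrt n}.
\end{equation}
The statement about total variation follows from Pinsker's inequality.

\subsubsection{Optimality}
The body in the theorem is $\Lambda_w$ with $W_j=n+j$. We realize $X$ by \eqref{eq:LorRep}, and write $G_n=E_1+\dots+E_{n+1}$ and $c_n=\sum_{j=1}^n(n+j)^{-1}$. Then
\[
X_1^*-c_n=\frac n{G_n}\bigg(\sum_{j=1}^n\Big(\frac1{n+j}-\frac{c_n}n\Big)E_j-\frac{c_n}nE_{n+1}\bigg),
\]
and the coefficients in the sum over $j$ add up to zero. By the central limit theorem, $\sqrt n(X_1^*-c_n)$ converges in distribution to a centered Gaussian variable $\zeta$ with variance
\[
\int_0^1\Big(\frac1{1+u}-\log2\Big)^2\dint u>0 .
\]

Fix $\alpha>0$ and let $l=\lfloor\alpha\sqrt n\rfloor$. Let $M_1=\max_{i\le l}|X_i|$ and $M_2=\max_{l<i\le2l}|X_i|$, and define the ranks $J_1,J_2$ by $M_b=X^*_{J_b}$. They depend only on the random permutation, so they are independent of $X^*$. Moreover, $(J_1,J_2)/\sqrt n$ converges in distribution to a pair $(\eta_1,\eta_2)$ of independent exponential variables with rate $\alpha$. By the law of large numbers,
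\[
\sqrt n\,(X_1^*-M_b)-\frac{J_b}{\sqrt n}=\frac{n^{3/2}}{G_n}\sum_{j<J_b}\frac{E_j}{n+j}-\frac{J_b}{\sqrt n}\longrightarrow0
\]
in probability. Hence $\sqrt n(M_1-c_n,M_2-c_n)$ converges in distribution to $(\zeta-\eta_1,\zeta-\eta_2)$, where $\zeta,\eta_1,\eta_2$ are independent. The two components of the limit have positive covariance.

Under $\mu_1^{\otimes2l}$, on the other hand, $M_1$ and $M_2$ are independent. So $d_{\rm TV}(\mu_{2l},\mu_1^{\otimes2l})$ cannot tend to zero along any subsequence. As $d_{\rm TV}(\mu_k,\mu_1^{\otimes k})$ is non-decreasing in $k$ and $\alpha$ is arbitrary, the condition $k_n=o(\sqrt n)$ is necessary. Taking $\alpha=1$, Pinsker's inequality and the first inequality in \eqref{eq:Han} also show that $n\,h(X_1)-h(X)\ge c\sqrt n$ for large $n$. \hfill$\Box$

\subsection{Proof of the large deviations principle (Theorem \ref{thm:C})}\label{sec:C}

Let $\cC=\{\rho:N(\rho)\le1\}$. First moments are bounded on $\cC$, and weak convergence implies almost everywhere convergence of quantile functions. Hence $\cC$ is weakly compact. For a Borel set $A$ of probability measures, put $v_n(A)=\vol_n\{x\in K_n:L_x\in A\}$. We shall prove that
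\begin{equation}\label{eq:LDPvol}
\limsup_{n\to\infty}\frac{\log v_n(F)}n\le\sup_{F\cap\cC}h\qquad\text{and}\qquad\liminf_{n\to\infty}\frac{\log v_n(O)}n\ge\sup_{O\cap\cC}h
\end{equation}
for closed $F$ and open $O$. Applied to the whole space, \eqref{eq:LDPvol} gives the volume asymptotics. Division by $\vol_n(K_n)$ then gives the LDP.

\subsubsection{The upper bound}
Let $\gamma$ be the standard Cauchy distribution and write its density as $e^{-V}$. Since $V(t)=o(|t|)$ at infinity, the map $\rho\mapsto\int V\,\dint\rho$ is bounded and continuous on $\cC$. On this set,
\[
h(\rho)=\int V\,\dint\rho-\KL(\rho\,\|\,\gamma).
\]
So $h$ is upper semi-continuous and bounded above on $\cC$, and it is finite at the uniform distribution on a small interval around zero. Thus $h_N$ is finite and attained, and $\rate$ is a good rate function. Furthermore,
\[
v_n(F)=\int\exp\Big(n\int V\,\dint L_x\Big)\mathbf 1_{\{L_x\in F\cap\cC\}}\,\gamma^{\otimes n}(\dint x).
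\]
Sanov's theorem and the upper bound in Varadhan's lemma \cite[Theorem 6.2.10 and Section 4.3]{DZ} give the first inequality in \eqref{eq:LDPvol}.

\subsubsection{The lower bound}
Let $\rho\in O\cap\cC$ have finite entropy. Conditioning $\rho$ on $[-R,R]$ does not increase $N(\rho)$, and it changes $\rho$ and $h(\rho)$ arbitrarily little when $R$ is large. We may therefore assume that $\rho$ has bounded support. Let $Q$ be the decreasing rearrangement of the modulus of its quantile function.

Let $\rho_\varepsilon$ be the image of $\rho$ under $t\mapsto(1-\varepsilon)t$, with $\varepsilon>0$ so small that $\rho_\varepsilon\in O$. Let $Y$ have distribution $\rho_\varepsilon^{\otimes n}$, and let $Q_n$ be the step function on $(0,1)$ with values $Y_1^*,\dots,Y_n^*$ on consecutive intervals of length $1/n$. Choose $u_0>0$ with $Q(u_0)\ge(1-\varepsilon)Q(0+)$. Then almost surely $Q_n\le Q$ on $(0,u_0]$. Moreover, $\|Q_n-(1-\varepsilon)Q\|_{L_1}\to0$ in probability. When this norm is at most $\varepsilon\int_0^{u_0}Q$, we have
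\[
\int_0^uQ_n\le\int_0^uQ\qquad\text{for all }u\in(0,1),
\]
and then $Y\in K_n$ by \eqref{eq:HLP}.

By the law of large numbers, the following three events thus hold together with probability tending to one: $Y\in K_n$, $L_Y\in O$, and the density of $Y$ at $Y$ is at most $e^{-n(h(\rho_\varepsilon)-\varepsilon)}$. Hence $v_n(O)\ge\frac12e^{n(h(\rho_\varepsilon)-\varepsilon)}$ for large $n$. Since $h(\rho_\varepsilon)=h(\rho)+\log(1-\varepsilon)$, letting $\varepsilon\to0$ proves the second inequality in \eqref{eq:LDPvol}.

\subsubsection{The minimizer}
Let $\rho$ maximize $h$ on $\cC$. The average of $\rho$ and its reflection has the same norm. As entropy is strictly concave, $\rho$ is even. The log-concave projection $\hat\rho$ is dominated by $\rho$ on all convex functions, in particular on $t\mapsto(|t|-a)_+$ for $a\ge0$. By \eqref{eq:HLP} it belongs to $\cC$, and \eqref{eq:proj} forces $\rho=\hat\rho$. So $\rho$ is log-concave. Its quantile function $q$ is then locally absolutely continuous, with $q(1/2)=0$ and $h(\rho)=\int_0^1\log q'$.

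If $q_0$ and $q_1$ belong to two maximizers, then $(q_0+q_1)/2$ is the quantile function of a measure in $\cC$. Strict concavity of the logarithm gives $q_0'=q_1'$ almost everywhere, and hence $q_0=q_1$. \hfill$\Box$

\end{document}
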